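\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\IS}{\mathrm{IS}}
\newcommand{\un}[2]{\langle #1,#2\rangle}
\newcommand{\B}{\mathcal B}

\title{Independent Systems of Word Equations:\\
The Optimal Bound for Three Variables\\ and an Exponential Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two results on independent systems of constant-free word equations.
The first is that such a system on three variables has at most four equations,
and at most three if it has a nonperiodic solution.
The best bounds proved so far were 18 and 17,
and a recent example of Hamai shows that the new bounds are optimal.
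The second is that there are independent systems of $2^{n-1}$ equations on $n$ variables.
The largest systems known before were of size $\Theta(n^4)$.
Whether the size is bounded for a fixed $n \geq 4$ remains open.
\end{abstract}

\section{Introduction}

How many equations can be imposed on $n$ unknown words
before one of them follows from the others?
A system in which no equation follows from the rest is called independent.
Ehrenfeucht's conjecture,
proved by Albert and Lawrence~\cite{AlLa85} and by Guba~\cite{Gu86},
implies that independent systems are finite, but says nothing about their size.
Let $\IS(n)$ be the supremum of the sizes
of independent systems of constant-free equations on $n$ variables,
and let $\IS'(n)$ be the supremum for systems with a nonperiodic solution.
Karhum\"aki and Plandowski~\cite{KaPl96} proved that $\IS(n) = \Omega(n^4)$,
and obtained $\Omega(n^3)$ when the empty word is not allowed as a value.
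Since then, only the constant factor has been improved~\cite{KaSa11}.

Most of the work has concentrated on three variables.
The conjectured values, going back to Culik and Karhum\"aki~\cite{CuKa83},
were $\IS'(3) = 2$ and $\IS(3) = 3$.
After a series of bounds depending on the lengths of the equations~\cite{Sa15,HoZe15,NoSa18},
Nowotka and Saarela~\cite{NoSa22} proved that
a one-variable equation with constants has at most three solutions or infinitely many,
and deduced that $\IS'(3) \leq 17$ and $\IS(3) \leq 18$.
Very recently, Hamai~\cite{Ha26} disproved the conjectures
by showing that $\IS'(3) \geq 3$ and $\IS(3) \geq 4$.
That preprint also announces an argument for the matching upper bounds, but does not contain it.

In this article, we prove these upper bounds, so
\[
    \IS'(3) = 3 \qquad\text{and}\qquad \IS(3) = 4.
\]
They follow from a stronger statement:
If a nontrivial balanced three-variable equation has four inequivalent nonperiodic solutions,
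then two of them already determine its whole solution set.
For an arbitrary number of variables, we prove that
\[
    \IS(n) \geq 2^{n-1},
\]
so there is no polynomial upper bound. For $n = 3$, this lower bound is exact.

As in~\cite{NoSa18,NoSa22}, the upper bound relies on
the classification of Budkina and Markov~\cite{BuMa73} and on the one-variable theorem.
The main new tool compares solutions from different classes:
We attach a function of a real parameter to each solution,
and show that the cross-ratio of four such functions is constant.
This combines the polynomials of~\cite{Sa15,HoZe15}
with the sums, heights and areas of~\cite{Sa17,NoSa22}.
The lower bound has a short proof.
It tests an equality by commutation with an extra variable.
This idea is used once in the $\Theta(n^4)$ construction of~\cite{KaPl96,KaSa11},
and we show how to iterate it.

\section{Preliminaries}

Let $\Xi$ be an alphabet of variables and $\Gamma \supseteq \{a,b\}$ an alphabet of constants.
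An \emph{equation} is a pair $(U,V) \in \Xi^* \times \Xi^*$,
and a morphism $h: \Xi^* \to \Gamma^*$ is its \emph{solution} if $h(U) = h(V)$.
The equation is \emph{trivial} if $U = V$,
and \emph{balanced} if each variable occurs equally often in $U$ and $V$.
A balanced equation is \emph{reduced}
if its sides begin with different variables and end with different variables.
A morphism is \emph{periodic} if its images are powers of one word.
Periodic morphisms satisfy all balanced equations.

Equations are \emph{equivalent} if they have the same solutions,
and morphisms are \emph{equivalent} if they satisfy the same equations.
A system is \emph{independent} if each of its equations has a \emph{witness},
that is, a morphism that fails this equation and satisfies the others.

\begin{theorem}[\cite{Ha26}] \label{thm:hamai}
There is an independent system of four equations on three variables
with nonerasing nonperiodic witnesses.
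\end{theorem}

Constants are allowed only when we speak of \emph{one-variable equations}.
The first claim below combines the main theorem of~\cite{NoSa22} with a result of~\cite{LaPl11},
and the second is \cite[Lemma~1]{DaPl11}.

\begin{theorem} \label{thm:one}
Let $L$ be the set of words that solve a nontrivial one-variable equation.
\begin{enumerate}[(a)]
\item If $|L| \geq 4$, then $L = (uv)^*u$ for some words $u,v$ such that $uv$ is primitive.
\item If $uv$ is primitive and $L$ contains two words of $(uv)^+u$, then $(uv)^+u \subseteq L$.
\end{enumerate}
\end{theorem}

Until Lemma~\ref{lem:double}, we let $\Xi = \{X,Y,Z\}$
and write a morphism $h$ as $[h(X),h(Y),h(Z)]$.
Definitions and lemmas apply to every permutation of the variables,
and we exchange the letters $a$ and $b$ freely.

A \emph{gap} of a word over $\{a,b\}$ is the number of $a$'s between two consecutive $b$'s.
The \emph{core} of the word is its factor from the first $b$ to the last.
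Let $\un{c}{m} = (ba^c)^{m-1}b$.
A morphism
\[
    [a^p x a^q,\ a^{p'} y a^{q'},\ a], \qquad pp' = qq' = 0,
\]
with cores $x,y$ and \emph{offsets} $p,q,p',q'$
is \emph{$Z$-regular}, or regular with \emph{unit} $Z$, if at least one of the following holds:
\begin{itemize}
\item $y = b$; then the morphism is \emph{of type $X$},
\item $x = b$; then it is \emph{of type $Y$},
\item $x = \un{c}{m}$ and $y = \un{c}{n}$, where $\gcd(m,n) = 1$;
then it is \emph{uniform} with gap $c$ and parameters $(m,n)$.
\end{itemize}
A regular morphism is \emph{skew} if it has a positive offset and none of its images equals $b$.
A morphism $[w,b,a]$, where $w$ contains both letters, is \emph{explicit in $X$}.
It is both $Z$-regular and $Y$-regular.

A morphism is \emph{singular} if its images are $a^i, a^j, b$ in some order, where $\gcd(i,j) = 1$.
It is \emph{$Z$-singular} if it is $[a^i,b,a^j]$ or $[b,a^i,a^j]$ with $j \geq 1$.
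Regular and singular morphisms are called \emph{standard}.
We need only the following part of the classification of Budkina and Markov.
See~\cite{NoSa18} for the full list in terms of morphisms.

\begin{theorem}[\cite{BuMa73}] \label{thm:bm}
Every nonperiodic solution of a nontrivial three-variable equation
is equivalent to a standard morphism $h$ such that, if $h$ is skew,
then none of $h(X),h(Y),h(Z)$ contains $bb$.
\end{theorem}

\begin{example}
Standard morphisms with different units can be equivalent. Writing $\sim$ for equivalence,
\begin{align}
    [\un{1}{n},\ \un{1}{m+n},\ a] &\sim [a,\ (ab)^m a,\ \un{1}{n}], \label{eq:swap1}\\
    [(ab)^m,\ a,\ \un{1}{n}] &\sim [(ba)^m,\ \un{1}{n},\ a]. \label{eq:swap2}
\end{align}
Each morphism in \eqref{eq:swap1} maps the free group basis $(XZ,YZ,Z)$
to a triple $(r^n,r^{m+n},s)$,
and each morphism in \eqref{eq:swap2} maps the basis $(X,YZ,Y)$ to a triple $(r^m,r^n,s)$.
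Here $r$ and $s$ do not commute, so they generate a free group of rank two.
\end{example}

\section{Polynomials and sums of solutions}

For each variable or letter $S$, let $T_S$ be an indeterminate.
For a word $W$, let $T^W$ be its commutative image in these indeterminates, and let
\[
    F_S(W) = \sum_{W = W'SW''} T^{W'}.
\]
These are the abelianized Fox derivatives~\cite{Fo53}, and together they determine $W$.
The \emph{vector} of an equation $(U,V)$ is $F = (F_S(U) - F_S(V))_{S \in \Xi}$.

For a standard morphism $h$, the vectors
$\alpha_h = (|h(S)|_a)_{S \in \Xi}$ and $\beta_h = (|h(S)|_b)_{S \in \Xi}$
are linearly independent. Their span in $\Q^3$ is the \emph{plane} of $h$.
The next lemma follows the ideas of~\cite{Sa15,HoZe15},
and its last part is due to Harju and Nowotka~\cite{HaNo03}.

\begin{lemma} \label{lem:plane}
Let $E$ and $E'$ be nontrivial equations.
\begin{enumerate}[(a)]
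\item Standard solutions of $E$ with the same plane are equivalent.
\item If $E$ and $E'$ are balanced and their common standard solutions have infinitely many planes,
then $E$ and $E'$ are equivalent.
\item If $E$ is not balanced and shares a nonperiodic solution with $E'$,
then every solution of $E$ satisfies $E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F,F'$ be the vectors of $E = (U,V)$ and $E'$.
For a standard $h$, let $\phi_h$ be the substitution $T_S \mapsto T^{h(S)}$,
and let $G_h^c = (F_c(h(S)))_{S \in \Xi}$ for $c \in \{a,b\}$. Then
\begin{equation} \label{eq:chain}
    F_c(h(U)) - F_c(h(V)) = \phi_h(F) \cdot G_h^c.
\end{equation}
Thus $h$ satisfies $E$ if and only if $\phi_h(F)$ is orthogonal to $G_h^a$ and $G_h^b$.
These two vectors are independent, because at $T_a = T_b = 1$ they are $\alpha_h$ and $\beta_h$.

We have $\phi_h(F) \ne 0$.
Indeed, cancelling a common prefix only divides $F$ by a monomial, and $h$ erases at most one variable.
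So we can assume that $U$ begins with $S$
and that $V$ is empty or begins with another variable that is not erased.
Then the $S$-component of $\phi_h(F)$ has a nonzero constant term.

It follows that a standard solution $h$ of $E$ satisfies $E'$
if and only if $\phi_h(F \times F') = 0$.
Two monomials have the same image under $\phi_h$ exactly when
the difference of their exponent vectors is orthogonal to the plane of $h$.
This proves (a).
It also shows that $\phi_h$ annihilates a given nonzero polynomial for only finitely many planes.
In (b), we therefore have $F \times F' = 0$, and the claim follows from Theorem~\ref{thm:bm}.

In (c), the condition $|h(U)| = |h(V)|$ defines a plane,
which must be the plane of every standard solution of $E$.
By (a), all nonperiodic solutions of $E$ satisfy $E'$.
The length condition of $E'$ then holds on this plane, so the periodic solutions of $E$ satisfy $E'$ too.
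\end{proof}

Let $\lambda = (\lambda(X),\lambda(Y),\lambda(Z))$ be a vector in the plane of $h$.
There are unique values $\lambda(a),\lambda(b)$, depending on $h$,
such that $\lambda(h(S)) = \lambda(S)$ for all $S$,
where $\lambda(w)$ is the \emph{sum} of the values of the letters of $w$.
The \emph{height} of an occurrence of $b$ in $w$ is the sum of the prefix before it.
Let $J(w)$ be the sum of $t^{\,\text{height}}$ over the occurrences of $b$ in $w$.
We view $J(w)$ both as a function of $t > 0$
and as an element of the field $K$ generated by the rational powers of $t$.

The limits $t \to \infty$ and $t \to 0$ are called the \emph{ends}.
At an end, $f \ll g$ means that $f/g \to 0$,
$f \lesssim g$ means that $f/g$ is bounded,
and $f \asymp g$ means that $f \lesssim g \lesssim f$.

The \emph{area matrix} of a balanced equation with vector $F$
is the matrix $\omega = (\partial F_S / \partial T_{S'})$ at $T = (1,1,1)$.
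It is antisymmetric.
If we delete $Z$ and draw the two sides as lattice paths,
then $\pm\omega_{XY}$ is the signed area between them.
If $\omega \ne 0$, its kernel is spanned by $(\omega_{YZ},\omega_{ZX},\omega_{XY})$.

\begin{lemma} \label{lem:cross}
Let a balanced equation have area matrix $\omega \ne 0$, and let $\lambda \in \Q^3$ span its kernel.
Then $\lambda$ is in the plane of every standard solution.
Let $h_1,\dots,h_4$ be standard solutions with different planes,
and assume that no $\beta_{h_i}$ is parallel to $\lambda$.
Let $\tau = (t^{\lambda(S)} - 1)_{S \in \Xi}$.
Then the vectors $J_i = (J(h_i(S)))_{S \in \Xi}$
define four distinct points on the projective line of $K^3/K\tau$,
and their cross-ratio does not depend on $t$.
\end{lemma}

\begin{proof}
Let $h$ be a standard solution. Since $F(1,1,1) = 0$,
differentiating $\phi_h(F) \cdot G_h^b = 0$ with respect to $T_a$ at $T_a = T_b = 1$
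gives $\beta_h^\top \omega \alpha_h = 0$.
This means that $\det(\alpha_h,\beta_h,\lambda) = 0$, which is the first claim.

Write $t^\lambda = (t^{\lambda(S)})_{S \in \Xi}$.
By \eqref{eq:chain}, $F(t^\lambda)$ is orthogonal to four vectors
whose values at $t = 1$ are $\alpha_{h_1},\beta_{h_1},\alpha_{h_2},\beta_{h_2}$.
These span $\Q^3$, so $F(t^\lambda) = 0$.
Let $N$ be the matrix $(T_{S'}\, \partial F_S / \partial T_{S'})$ at $T = t^\lambda$.
Differentiating $F(t^\lambda) = 0$ gives $N\lambda = 0$,
and differentiating the identity $\sum_S F_S (T_S - 1) = T^U - T^V = 0$ gives $\tau^\top N = 0$.
At $t = 1$ we have $N = \omega$, so $N$ has rank two.
It thus defines a nondegenerate pairing between $K^3/K\tau$ and $K^3/K\lambda$.

In $\phi_{h_i}(F) \cdot G_{h_i}^b = 0$,
put $T_a = t^{\lambda(a)}$ and $T_b = \xi t^{\lambda(b)}$, and differentiate at $\xi = 1$.
The result is $J_i^\top N \beta_{h_i} = 0$.
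Also $J_i \notin K\tau$, because $J_i \times \tau/(t-1)$
tends to $\beta_{h_i} \times \lambda \ne 0$ as $t \to 1$.
So the points $J_i$ are the images of the points $\beta_{h_i}$ under a projective isomorphism.
The latter points are distinct and do not depend on $t$.
\end{proof}

We often use Lemma~\ref{lem:cross} in the following form, called the \emph{splitting rule}:
If $f_1,\dots,f_4 \in K \cup \{\infty\}$ are the four points in some projective coordinate,
then $f_1,f_2 \ll f_3,f_4$ cannot hold at either end.
Otherwise the constant $(f_3-f_1)(f_4-f_2)/((f_3-f_2)(f_4-f_1))$ would be $1$,
which is impossible for distinct points.

\section{Rigid pairs}

Two morphisms form a \emph{rigid pair}
if all nontrivial balanced equations that they both satisfy are equivalent.
By Lemma~\ref{lem:plane}(b), it is enough to find standard morphisms with infinitely many planes
that satisfy all these equations.
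In this section, we collect ways to recognize rigid pairs.

We begin with some observations about a reduced equation that has a $Z$-regular solution.
The first variable other than $Z$ is $X$ on one side and $Y$ on the other,
since otherwise the first $b$'s would not match.
In particular, no standard solution erases $Z$.
The position of the first $b$ determines $p - p'$, and that of the last $b$ determines $q - q'$.
So all $Z$-regular solutions have the same offsets.

The sides begin with $Z^kY$ and $U_0Y$, where $U_0 \in \{X,Z\}^*$ contains $X$.
For solutions $h$ of type $Y$, we have
\begin{equation} \label{eq:v}
    h(U_0)a^{p'} = a^{k+p'}v,
\end{equation}
where $v$ does not depend on $h$.
The core $y$ is a prefix of $vy$, and hence of $v^\infty$.
By this and its mirror image, if two solutions are of type $Y$,
then the shorter core $y$ is a prefix and a suffix of the longer one.

On each side, the gap between the cores of two consecutive occurrences of variables from $\{X,Y\}$
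is the same for all $Z$-regular solutions.
Cutting at the gaps different from $c$ divides these occurrences into \emph{$c$-blocks}.
If there is a uniform solution with gap $c$,
then the two sides have the same sequence of gaps between their $c$-blocks,
and corresponding blocks contain equally many $b$'s under this solution.

\begin{lemma} \label{lem:block}
Let a reduced equation have a uniform $Z$-regular solution $h$
with gap $c$ and parameters $(m,n)$, where $n \geq 2$.
Let $B_X$ and $B_Y$ be the first $c$-blocks of the two sides, beginning with $X$ and $Y$, respectively.
\begin{enumerate}[(a)]
\item The block $B_X$ has at least two members.
\item Let $g$ be a $Z$-regular solution of type $X$ that is not uniform with gap $c$,
and let $x_g$ be the core of $g(X)$.
Then $B_Y$ consists of $N \geq m$ occurrences of $Y$, and $\un{c}{N}$ is a proper prefix of $x_g$.
If $B_X$ contains $Y$, then $N > m$.
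\item If, moreover, $\lambda$ is in the planes of $g$ and $h$, and $\mu = \lambda(ba^c) \ne 0$ for $h$,
then $J(x_h)/J(y_h) \ll J(x_g)$ at both ends, where $x_h,y_h$ are the cores of $h$.
\end{enumerate}
The mirror images of (a) and (b) hold for the last blocks.
\end{lemma}

\begin{proof}
(a) Otherwise $B_Y$ has exactly $m$ letters $b$ under $h$.
Then it contains no $X$, so $n$ divides $m$, a contradiction.

(b) If $B_Y$ contained $X$, then $x_g$ would be a prefix of $(ba^c)^k x_g$ for some $k \geq 1$,
and $g$ would be uniform with gap $c$.
So $B_Y$ consists of some number $N$ of occurrences of $Y$.
One of $x_g$ and $\un{c}{N}$ is a prefix of the other, and $x_g$ must be the longer one.
If $B_X$ has $k$ occurrences of $X$ and $l$ of $Y$, then $km + ln = Nn$.
So $n$ divides $k$, and $N \geq m + l$.

(c) The sums of the cores and the value of $a$ are the same for $g$ and $h$.
Thus, for $g$, we have $\lambda(ba^c) = n\mu$,
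and the last $b$ of $x_g$ has height $\delta = (m-n)\mu \ne 0$.
If $m < n$, then
$J(x_h)/J(y_h) \asymp (1+t^{-\delta})^{-1} \ll 1 + t^\delta \leq J(x_g)$.
If $m > n$, then $J(x_h)/J(y_h) \asymp 1 + t^\delta$.
By (b), $x_g$ has $b$'s at heights $(m-1)n\mu$ and $\delta - (m-1)n\mu$,
and both $0$ and $\delta$ lie strictly between these.
\end{proof}

\begin{lemma} \label{lem:rigid}
Two $Z$-regular morphisms with the same offsets and different planes form a rigid pair if
\begin{enumerate}[(a)]
\item they are uniform with the same gap $c$, or
\item they are of type $Y$ and their cores $y$ are in $(uv)^+u$, where $uv$ is primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a reduced equation satisfied by both.
In case (a), corresponding $c$-blocks have equally many $b$'s for two nonproportional pairs $(m,n)$.
So they have equally many $X$'s and equally many $Y$'s, and the equation holds for all parameters.
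In case (b), it holds for all cores in $(uv)^+u$ by Theorem~\ref{thm:one}(b).
The plane of a $Z$-regular morphism determines the ratio $|x|_b : |y|_b$,
so both families have infinitely many planes.
\end{proof}

The next lemma is the place where the bound three for one-variable equations is used.

\begin{lemma} \label{lem:three}
Let $h_1,h_2,h_3,g$ be standard solutions of a reduced equation, with different planes,
and let $h_1,h_2,h_3$ be $Z$-regular of type $Y$.
Assume that $g$ is $Z$-regular, or that $h_1(X) = b$ and $g(X),g(Z)$ do not commute.
Then two of $h_1,h_2,h_3$ form a rigid pair.
\end{lemma}

\begin{proof}
There is an injective morphism $\theta$ such that every $\theta \circ h_i$ agrees with $g$ on $X$ and $Z$:
It maps $a$ to $g(Z)$, and it maps $b$ to the core of $g(X)$ in the first case and to $g(X)$ in the second.
Substituting $g(X)$ and $g(Z)$ in the equation gives a nontrivial one-variable equation
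with the four distinct solutions $g(Y)$ and $\theta(h_i(Y))$.
By Theorem~\ref{thm:one}(a), they are in a set $(uv)^*u$ with $uv$ primitive.

Let $|h_1(Y)| < |h_2(Y)| < |h_3(Y)|$.
Then $h_3(Y) = h_2(Y)w$, where $w$ contains $b$,
$\theta(h_2(Y)) \in (uv)^+u$, and $\theta(w) \in (vu)^+$.
By Theorem~\ref{thm:one}(b) and the injectivity of $\theta$,
every equation satisfied by $h_2$ and $h_3$ is satisfied by
all the regular morphisms $[h_2(X),h_2(Y)w^k,a]$, $k \geq 0$.
\end{proof}

Finally, we need a family in which the unit varies. Fix $p,p' \geq 1$.
Let $\B$ consist of the $X$-regular morphisms
\begin{equation} \label{eq:B}
    [a,\ a^p(ba^p)^m,\ (wa^p)^{n-1}w], \qquad w = \un{2p}{p'},
\end{equation}
where $m,n \geq 1$ are coprime and $m = 1$ unless $p' = 1$,
and of the $Y$-regular morphisms obtained by exchanging the roles of $(X,p)$ and $(Y,p')$.

\begin{lemma} \label{lem:B}
Any two members of $\B$ with different planes form a rigid pair.
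\end{lemma}

\begin{proof}
Let the morphisms be $h$ and $g$, where, by symmetry, $h$ is \eqref{eq:B}.
Let $C = X^pZ$, $D = Y^{p'}Z$ and $r = a^pw$.
Then $h(C) = r^n$, $h(Y^{p'}) = r^ma^p$ and $h(D) = r^{m+n}$.
So every member of $\B$ factors through the group $G = \langle X,Y,Z \mid CD = DC \rangle$.
It is enough to show that every equation $(U,V)$ satisfied by $h$ and $g$ holds in $G$.
We use induction on its length, and can assume that the sides begin with different variables.
Then one of them begins with $C$.

Write $U = U_0U_1$ and $V = V_0V_1$, where $U_0,V_0$ are the longest prefixes in $\{C,D\}^*$.
For $W \in \{U_1,V_1\}$, let $e(W) = 1$ if $W$ begins with $Y^{p'}$ or with $Y^kC$, $0 < k < p'$,
and let $e(W) = 0$ otherwise.
The image of a word begins with $a^pb$ only if the word begins with $Y$ or $C$.
It follows that the largest power of $r$ that is a prefix of $h(W)$ is $r^{me(W)}$,
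and that $h(W)$ begins with $ra^{2p}b$ in the case $Y^kC$.

Let $d_C$ be the number of factors $C$ in $U_0$ minus the number in $V_0$, and define $d_D$ likewise.
Let $d = d_C + d_D$ and $\eta = e(U_1) - e(V_1)$.
Counting the initial factors $r$ of $h(U) = h(V)$ gives
\[
    (n/m)\, d + d_D + \eta = 0.
\]
If $g$ is $X$-regular, the same holds with another ratio $n/m$, so $d = 0$.
If $g$ is $Y$-regular, we get $(n'/m')\, d + d_C + \eta' = 0$,
where $\eta'$ comes from the symmetric function $e'$.
Since $e(W) = 1$ and $e'(W) = 1$ require different first variables, $|\eta + \eta'| \leq 1$.
Adding the two equalities gives $|d| < 1$, so again $d = 0$.

If $\eta = 0$, then $U_0 = V_0$ in $G$, and we apply the induction hypothesis to $(U_1,V_1)$.
Otherwise we can assume that $\eta = 1$.
Then $U_0$ contains $C$, $V_0$ contains $D$, and $V_0 = U_0DC^{-1}$ in $G$.
In $G$, the equation thus becomes $U_1 = Y^{p'}X^{-p}V_1$.
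If $U_1 = Y^{p'}U_2$, this is the shorter equation $(X^pU_2,V_1)$.
If not, then $h(U_1) = r^mh(V_1)$ begins with $ra^{2p}b$, and $m = 1$.
Then $V_1 = X^pV_2$, and we get the shorter equation $(U_1,Y^{p'}V_2)$.
\end{proof}

\section{Solutions in normal form}

Consider four standard solutions of a reduced equation, with different planes.
They have a \emph{common unit} $Z$ if each is $Z$-regular or $Z$-singular, and at least one is $Z$-regular.
They are \emph{mixed} if the following conditions hold:
\begin{enumerate}[(M1)]
\item The sides begin with $X^pZ$ and $Y^{p'}Z$ and end, in some order, with $ZX^q$ and $ZY^{q'}$,
where $p,q,p',q' \geq 1$.
\item Each solution is $X$-regular, $Y$-regular, or $[a^i,a^j,b]$ with $i,j \geq 1$.
\item At least one is $X$-regular, at least one is $Y$-regular, and at least one is skew.
\end{enumerate}

\begin{lemma} \label{lem:normal}
Four pairwise inequivalent nonperiodic solutions of a reduced equation
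can be replaced by equivalent standard solutions that,
after a renaming of the variables, have a common unit or are mixed.
\end{lemma}

\begin{proof}
Choose the solutions as in Theorem~\ref{thm:bm}. Their planes differ by Lemma~\ref{lem:plane}(a).
Each is singular, explicit, skew, or \emph{plain},
by which we mean uniform with zero offsets, $m,n \geq 2$ and $c \geq 1$.
By \eqref{eq:swap1}, we can assume that $c \geq 2$ for the plain ones.

Let the equation be $(U,V)$, where $U$ begins with $X$ and $V$ with $Y$.
In a nonerasing standard solution, exactly two images begin with the same letter,
and these must be the images of $X$ and $Y$.
An erased variable must be $X$ or $Y$. Similar remarks apply to the last variables.
For a skew solution, a factor $bb$ can occur only across a boundary between variables, on both sides.

\emph{Case 1: The last variables are $X$ and $Y$.}
If no solution is skew, then $Z$ is a common unit.
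Otherwise, we can assume that $h = [a,a^pya^q,z]$ is a skew solution,
where $p,q \geq 1$ and $y,z$ are cores.
No solution is plain:
If one were, then $V$ would begin with $YZZ$ by Lemma~\ref{lem:block}(a).
The factor $bb$ in $h(ZZ)$ would give a prefix $U'Z$ of $U$ with $h(U') = h(Y)$.
Then $U' \in \{X,Z\}^*$, which is impossible because $|z|_b \geq 2$ is coprime to $|y|_b$.
So each solution is $X$-regular, $Y$-regular, or $[a^i,a^j,b]$.
The unit of a regular solution is never erased.
Thus the solutions are mixed if one of them is $Y$-regular, and have the common unit $X$ otherwise.

\emph{Case 2: The last variables are $X$ and $Z$.}
(The case of $Y$ and $Z$ is symmetric.)
Each solution is $[\eps,a,b]$, explicit in $X$, or skew.

Suppose that $h = [a,a^py,za^q]$ is a skew solution with unit $X$. Then $X$ is not erased.
If some solution were $Y$-regular, then $V$ would begin with $Y^kZ$,
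and the factor $bb$ in $h(YZ)$ would give a prefix $U'$ of $U$ with $h(U') = h(Y^k)$.
Only $h(Y)$ ends with $b$, so $U' = Y^k$, a contradiction.
By symmetry, no solution is $Z$-regular, and $X$ is a common unit.

Otherwise, the skew solutions are of the forms $h = [a^px,a,z]$ and $g = [x'a^q,y,a]$,
where $y,z \ne b$.
If one form is missing, then $Y$ or $Z$ is a common unit, so assume that both occur.
Then $V$ begins with $Y^pZ$.
If $p \geq 2$, the factor $bb$ in $g(YY)$ gives a prefix $U'$ of $U$ with $g(U') = g(Y)$,
and then $U' = Y$, a contradiction.
So $p = 1$, and symmetrically $q = 1$.
If all solutions of one of the two forms have only gaps equal to one,
then \eqref{eq:swap2} produces a common unit.

It remains to exclude the possibility that both $h$ and $g$ have a gap greater than one.
Let $U$ begin with $X^iS$, where $S \in \{Y,Z\}$.
If $h$ is uniform, then $S = Y$ by Lemma~\ref{lem:block}(a).
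If not, then $x = b$, and again $S = Y$,
because otherwise $z$ would be a proper prefix of $b(ab)^{i-1}b$.
Under $g$, the gap after the first $X$ is therefore one,
so $g$ is not uniform by Lemma~\ref{lem:block}(a).
Thus $x' = b$ and $y$ is a prefix of $(ba)^iy$.
Then all gaps of $y$ are one, a contradiction.
\end{proof}

\section{Solutions with a common unit}

\begin{lemma} \label{lem:common}
Among four solutions with a common unit, there is a rigid pair.
\end{lemma}

\begin{proof}
Let the unit be $Z$, and assume that there is no rigid pair.

We first make the area nonzero.
Take the shortest prefixes $U',V'$ of the two sides that end with $X$ or $Y$
and have equally many $X$'s and equally many $Y$'s.
Under a $Z$-regular solution, their images differ only in the final offsets.
Appending a power of $Z$ to one of them therefore gives a reduced equation
satisfied by all the $Z$-regular solutions.
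A $Z$-singular solution also satisfies it,
because the two images agree up to their last $b$ and have the same length.
We work with this equation.
Its lattice paths in $X$ and $Y$ meet only at their endpoints, so $\omega_{XY} \ne 0$,
and Lemma~\ref{lem:cross} applies with $\lambda(Z) = 1$.

As the projective coordinate of a regular solution with cores $x,y$, we use $f = J(y)/J(x)$.
A singular solution $h_\infty = [a^i,b,a^j]$ has $f = \infty$,
and a singular solution $h_0 = [b,a^i,a^j]$ has $f = 0$.
So there is at most one of each.
Comparing the positions of the first and last $b$ shows that
$p' = q' = 0$ if $h_\infty$ occurs, and $p = q = 0$ if $h_0$ occurs.

The number $\delta = \lambda(y) - \lambda(x)$ is the same for all regular solutions.
Call $h$ \emph{$Y$-long} if $|h(Y)|_b > |h(X)|_b$, and \emph{$X$-long} in the opposite case.
In type $Y$, the last $b$ of $y$ has height $\delta$,
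and for a uniform solution $J(x)$ and $J(y)$ are geometric sums. Thus, at both ends,
\begin{equation} \label{eq:long}
    1 + t^\delta \lesssim f \ \text{ for $Y$-long solutions}, \qquad
    f \lesssim (1 + t^{-\delta})^{-1} \ \text{ for $X$-long solutions}.
\end{equation}
Let $H$ be the set of those of the four solutions that are of type $Y$ or equal to $h_\infty$.

\emph{Claim: $|H| \leq 2$.}
If $h_\infty$ does not occur, this follows from Lemma~\ref{lem:three}.
So suppose that $H$ contains $h_\infty$ and two solutions of type $Y$.
In \eqref{eq:v}, we now have $k = p$, and $U_0$ begins with $X$.
The solution $h_\infty$ shows that $\lambda(U_0) = p$ and $\lambda(X) \geq 0$, so $\lambda(v) = 0$.
Factor $v$ into \emph{steps} $ba^l$.
A step with $l \geq p + q$ has sum at least $\lambda(X) \geq 0$,
and this applies to all steps except possibly the last.
If all steps had sum zero, the two solutions would be uniform with the same gap,
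contrary to Lemma~\ref{lem:rigid}(a).
So the last step, and only that step, is negative.
Hence $v$ is primitive, $p + q > 0$, and $h_0$ does not occur.

Let the two cores be $y_1 = v^{e_1}u_1$ and $y_2 = v^{e_2}u_2$,
where $|y_1| < |y_2|$ and $u_1,u_2$ are prefixes of $v$ ending with $b$.
Recall that $y_1$ is a suffix of $y_2$.
If $e_1 \geq 1$, then the last negative steps match and $u_1 = u_2$, contrary to Lemma~\ref{lem:rigid}(b).
So $e_1 = 0$, and $u_1$ is a prefix and a suffix of $u_2$ with the same sum.
Hence either $u_1 = u_2$, or all $b$'s of $u_2$ have height zero and $\delta = 0$.
In both cases $e_2 \geq 1$, in the second by Lemma~\ref{lem:rigid}(a).
This applies to any two solutions of type $Y$, so there cannot be three.
The fourth solution $h$ is thus regular and not of type $Y$.
By Lemma~\ref{lem:cross}, there is a constant $\kappa \ne 0$ such that
\[
    f_h = J(y_1) + \kappa\,(J(y_2) - J(y_1)).
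\]
If $\delta = 0$, then $f_h$ and $J(y_1)$ are bounded as $t \to \infty$, but $J(y_2)$ is not.
So $u_1 = u_2 = u$ and $\delta > 0$, and $f_h = J(u) + \kappa e_2 J(v)$.
As $t \to 0$, the functions $J(u)$ and $J(v)$ tend to the same positive integer.
If $h$ is $X$-long, then $f_h \to 0$ by \eqref{eq:long},
so $f_h = J(u) - J(v) \leq 0$, which is impossible.
Otherwise $h$ is uniform with $n > m \geq 2$.
Then $f_h \asymp 1 \asymp J(y_2)$ as $t \to 0$,
contrary to Lemma~\ref{lem:block}(c) with $X$ and $Y$ exchanged.
This proves the claim. It also holds with $X$ and $Y$ exchanged.

Let $\delta \ne 0$. Then every solution is $X$-long or $Y$-long.
By \eqref{eq:long}, the splitting rule and symmetry, we can assume that at least three are $Y$-long.
The gap of a uniform $Y$-long solution is the gap after the initial $X$,
so there is at most one such solution by Lemma~\ref{lem:rigid}(a).
Therefore the four solutions are two nonuniform members of $H$,
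a uniform solution $h$ with $n > m \geq 2$, and an $X$-long solution $h'$.
By Lemma~\ref{lem:block}(c), $f_{h'} \ll f_h \ll f_g$ for both $g \in H$.
This contradicts the splitting rule.

Let $\delta = 0$. A uniform solution with $m \ne n$ then has $\lambda(ba^c) = 0$, so $c = -\lambda(x)$.
A solution with $m = n = 1$ is uniform with every gap.
Hence at most one solution is uniform, and its coordinate is constant.
By symmetry, we can assume that two of the others are $Y$-long, so they form $H$.
A nonuniform core has a $b$ of nonzero height, and a shorter core is a prefix of a longer one.
So the coordinates of both members of $H$ tend to infinity at the same end.
The other two coordinates are bounded, which again contradicts the splitting rule.
\end{proof}

\section{Mixed solutions}

\begin{lemma} \label{lem:mixed}
Let $(U,V)$ be a shortest nontrivial balanced equation satisfied by four given morphisms.
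If they are mixed, then there is a rigid pair among them.
\end{lemma}

\begin{proof}
Assume that there is no rigid pair.
We use the notation of (M1), with $U$ beginning with $X$.
Everything said about $X$-regular solutions has a counterpart for $Y$-regular ones.
The idea is to show that each unit has at most one skew and one explicit solution,
and then to compute the cross-ratio.

\emph{Step 1: The skew solutions.}
An $X$-regular solution is $h = [a,a^pya^q,z]$ with cores $y,z$.
It is explicit if $z = b$ and skew otherwise.
A skew solution is of one of two kinds:
\begin{enumerate}[(A)]
\item $y = \un{p+q}{m}$ and $z = \un{p+q}{n}$, where $p',q' \geq 2$ and $n \leq m\min(p',q')$,
\item $p = q$, $p' = q'$, and $h$ is the morphism \eqref{eq:B} with $n \geq 2$.
\end{enumerate}
To see this, let first $h$ be uniform with gap $c$.
By Lemma~\ref{lem:block}(a), $c = p+q$ if $p' \geq 2$, and $c = q$ if $p' = 1$.
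At the other end of the equation, $c = p+q$ if $q' \geq 2$, and $c = p$ if $q' = 1$.
This gives (A) or (B), where the bound on $n$ holds because $Y^{p'}$ and $Y^{q'}$ are whole blocks.
If $h$ is not uniform, then $y = b$.
Then $z$ is a prefix of a power of $\un{p+q}{p'}a^q$ and a suffix of a power of $a^p\un{p+q}{q'}$,
and it has two different gaps.
Hence $p = q$ and $p' = q'$, and we get (B).

At most one of the $X$-regular solutions is skew.
Two of the same kind would be a rigid pair by Lemma~\ref{lem:rigid}(a) or Lemma~\ref{lem:B}.
If one is of kind (B), then the gap after the first $Z$ of $U$ is $p$.
A solution of kind (A) then has $n = mp'$, so it is also in $\B$, and Lemma~\ref{lem:B} applies.

\emph{Step 2: The sums.}
Delete $X$ and consider the two lattice paths.
They start with $Z$ in $U$ and $Y$ in $V$.
When they next meet, after prefixes $U'$ and $V'$, the word $U'$ ends with $Y$ and $V'$ with $Z$.
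An $X$-regular solution shows that $(U',V'X^q)$ is balanced.
If $V'X^q$ is a prefix of $V$, then it is all of $V$ by minimality.
Otherwise $V'$ is followed by fewer than $q$ letters $X$.
The gap at this point is at least $q$, so the next variable in $V$ is $Y$.
The gap is then less than $p+q$, so the path of $U$ continues with $Z$.
By induction, the paths never cross, and $\omega \ne 0$.

Let $\lambda$ be as in Lemma~\ref{lem:cross}, and write
\[
    P = p\lambda(X), \quad Q = q\lambda(X), \quad
    P' = p'\lambda(Y), \quad Q' = q'\lambda(Y), \quad \nu = -\lambda(Z).
\]
An $X$-regular solution gives one of the following relations:
\begin{align*}
    &\text{explicit:} && \lambda(Y) = k\lambda(X) - l\nu, \text{ where $k \geq p+q$ and $l \geq 1$},\\
    &\text{kind (A):} && \lambda(Y) = m\mu, \quad P + Q - \nu = n\mu, \text{ where $\mu = \lambda(a^pba^q)$},\\
    &\text{kind (B):} && P' - P = m\mu, \quad P - \nu = n\mu, \text{ where $\mu = \lambda(a^pw)$}.
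\end{align*}
In each case $\nu = \sigma\lambda(X) - \rho\lambda(Y)$ with $\rho,\sigma > 0$.
A $Y$-regular solution gives such a relation with $X$ and $Y$ exchanged.
So $\lambda(X)$ and $\lambda(Y)$ have the same sign, and we take them positive.
If $\nu \leq 0$, the relations above give $P' > P$, and their counterparts give $P > P'$.
Thus $\nu > 0$. A solution of kind (A) also gives
\begin{equation} \label{eq:nu}
    \nu \geq P + Q - \min(P',Q').
\end{equation}
Call $\lambda$ \emph{flat} if $\nu = P = Q = P' = Q'$.
Then $p = q$ and $p' = q'$, and in kind (A) we have $n = mp'$.
So if $\lambda$ is flat, all skew solutions are in $\B$, and there is only one of them.
In the presence of a solution of kind (B), flatness means that $\mu = 0$.

\emph{Step 3: The explicit solutions.}
A solution $g$ explicit in $Y$ is \emph{excessive at $\infty$}
if a prefix of $g(Y)$ has sum greater than $\lambda(Y)$,
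and \emph{excessive at $0$} if a prefix has negative sum.
We show that every explicit solution is excessive at some end.
By (M3) and symmetry, assume that there is a skew $X$-regular solution $h$.

Let $g$ be explicit in $Y$, and let $h$ be of kind (A).
By Lemmas~\ref{lem:rigid}(a) and~\ref{lem:block}(b),
$g(Y)$ begins with $(a^pba^q)^N$, where $Nn = mp'$.
This prefix has sum $P' > \lambda(Y)$, and similarly there is a suffix of sum $Q' > \lambda(Y)$.
So in this case $g$ is excessive at \emph{both} ends.

In the other cases, suppose that $g$ is not excessive. We show that $\lambda$ is flat.
If $g$ is explicit in $X$, then its beginning and ending give $\nu \leq P',Q' \leq \lambda(X) \leq P,Q$.
Flatness follows from \eqref{eq:nu} in kind (A), and from $m\mu \leq 0 \leq n\mu$ in kind (B).
If $g$ is explicit in $Y$ and $h$ is of kind (B), then $\nu \leq P \leq \lambda(Y)$,
so $0 \leq n\mu < P$ and $m\mu \geq (p'-1)P$.
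Since $m = 1$ when $p' \geq 2$, we must have $p' = 1$.
Then $h$ is uniform, and the first block of $V$ contains $Z$.
By Lemma~\ref{lem:block}(b), $g(Y)$ has a $b$ at height $P + mn\mu$.
This is at most $\lambda(Y) = P + m\mu$, so $\mu = 0$.

But when $\lambda$ is flat, a solution that is explicit in $Y$ and not excessive
has $p' = 1$ and $g(Y) \in (a^pb)^+a^p$, and similarly for $X$.
So both $g$ and $h$ are in $\B$, a contradiction.

\emph{Step 4: The coordinate.}
Let $u_S = J(h(S))/(t^{\lambda(S)} - 1)$.
We use the projective coordinate $(u_Z - u_X)/(u_Y - u_X)$.
It is $\infty$ for a singular solution, so there is at most one such solution.
For an $X$-regular solution $h$, it is $-s_h$, where
\[
    s_h = \frac{t^{\lambda(Y)} - 1}{1 - t^{-\nu}} \cdot \frac{J(h(Z))}{J(h(Y))} > 0.
\]
For a $Y$-regular solution, it is $1 + s_h$, where $s_h$ is defined with $X$ in place of $Y$.
For an explicit solution, $s_h \to 0$ exactly at the ends where $h$ is excessive.
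In kinds (A) and (B), respectively,
\[
    s_h = \frac{t^{Q-\nu} - t^{-P}}{1 - t^{-\nu}}
    \qquad\text{and}\qquad
    s_h = \frac{t^{P'-P} - t^{-P}}{1 - t^{-\nu}} \cdot
    \frac{1 + t^\mu + \dots + t^{(n-1)\mu}}{1 + t^\mu + \dots + t^{(m-1)\mu}}.
\]
In kind (A), $s_h$ tends to zero at some end unless $\nu \leq P,Q$.
In kind (B), it tends to zero at neither end if $\mu \geq 0$, and it is constant if $\mu = 0$.
If $\mu < 0$, it tends to zero at both ends,
with $s_h \asymp t^{P'-P}$ at $\infty$ and $s_h \asymp t^{P-P'}$ at $0$.

Suppose that two solutions $g_1,g_2$ are explicit in $Y$.
One image of $Y$ is a prefix of the other, so $s_{g_1},s_{g_2} \to 0$ at a common end.
By the splitting rule, the coordinate of a third solution $h$ tends to zero there.
So $h$ is $X$-regular, and the fourth solution is $Y$-regular.
By Lemma~\ref{lem:three}, $h$ is skew, and then $\mu \ne 0$.
If $h$ is uniform, then $s_{g_i} \ll s_h$ by Lemma~\ref{lem:block}(c).
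Otherwise $h$ is of kind (B) with $p' \geq 2$ and $\mu < 0$.
Then again $s_{g_i} \ll s_h$, because $\lambda(Y) < P'$ and
$s_{g_i} \lesssim t^{\lambda(Y)-P}$ at $\infty$, $s_{g_i} \lesssim t^{P-\lambda(Y)}$ at $0$.
Both cases contradict the splitting rule.

\emph{Step 5: The cross-ratio.}
Each unit now has at most one explicit and one skew solution.
By symmetry, we can assume that there are an explicit $X$-regular solution $g$
and a skew $X$-regular solution $h$.

Suppose first that the other two are $Y$-regular, an explicit $g'$ and a skew $h'$.
Then $\lambda$ is not flat.
By Lemma~\ref{lem:B} and symmetry, we can assume that $h'$ is of kind (A).
Thus $\nu \geq P' + Q' - \min(P,Q)$, and $s_{g'} \to 0$ at both ends. The cross-ratio
\[
    \frac{(s_h - s_g)(s_{h'} - s_{g'})}{(1 + s_g + s_{g'})(1 + s_h + s_{h'})}
\]
is a nonzero constant.
So neither $s_h$ nor $s_{h'}$ tends to zero at an end where $g$ is excessive.
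If $h$ is of kind (B), this gives $\mu \geq 0$, and then $\nu \leq P \leq P' \leq 2P' - P \leq \nu$.
If $h$ is of kind (A), it applies to both ends and gives $\nu \leq P,Q,P',Q'$,
while adding the two lower bounds for $\nu$ gives $2\nu \geq \max(P,Q) + \max(P',Q')$.
In both cases $\lambda$ is flat, a contradiction.

So the other two are a singular solution and a $Y$-regular solution $g'$.
The singular solution gives $P = P'$ and $Q = Q'$, and
\[
    \kappa = \frac{s_h - s_g}{1 + s_g + s_{g'}}
\]
is a nonzero constant.
If $h$ is of kind (B), then $\mu = 0$.
If it is of kind (A), then $s_g \to 0$ at both ends, so $\nu \leq P,Q$, and \eqref{eq:nu} applies.
Either way, $\lambda$ is flat. Hence $h \in \B$, $s_h$ is constant, and $g'$ is explicit.
Since $\nu = p\lambda(X)$, the relation given by $g$ shows that
$\lambda(Y)$ is an integer multiple of $\lambda(X)$, and $g'$ shows the converse.
Thus $\lambda(X) = \lambda(Y)$ and $p = p'$.

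If $p \geq 2$, then both $g$ and $g'$ are excessive at $\infty$, so $\kappa = s_h$.
This is impossible, because $s_g$ and $s_{g'}$ are positive.
If $p = 1$, then $h$ is the morphism on the right in \eqref{eq:swap1},
and the singular solution is equivalent to $[b,b,a]$.
These form a rigid pair by Lemma~\ref{lem:rigid}(a), which is the final contradiction.
\end{proof}

\section{Main results}

\begin{theorem} \label{thm:four}
If a nontrivial balanced three-variable equation $E$
has four pairwise inequivalent nonperiodic solutions, then two of them form a rigid pair.
That is, every nontrivial balanced equation satisfied by these two is equivalent to $E$.
\end{theorem}

\begin{proof}
A shortest nontrivial balanced equation satisfied by the four morphisms is reduced.
Rigidity is preserved when morphisms are replaced by equivalent ones,
so the claim follows from Lemmas~\ref{lem:normal}, \ref{lem:common} and~\ref{lem:mixed}.
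\end{proof}

\begin{theorem} \label{thm:main}
We have $\IS'(3) = 3$ and $\IS(3) = 4$.
\end{theorem}

\begin{proof}
The lower bounds follow from Theorem~\ref{thm:hamai}.

Suppose that $E_1,\dots,E_4$ are independent, with witnesses $h_1,\dots,h_4$,
and have a common nonperiodic solution $h_0$.
The equations are nontrivial, and they are balanced by Lemma~\ref{lem:plane}(c).
So the witnesses are nonperiodic,
and $h_0,h_1,h_2,h_3$ are pairwise inequivalent nonperiodic solutions of $E_4$.
By Theorem~\ref{thm:four}, two of them form a rigid pair.
Choose $i \in \{1,2,3\}$ so that $h_i$ is not in the pair.
Both members of the pair satisfy $E_i$, so $E_i$ is equivalent to $E_4$, a contradiction.

Suppose that five equations are independent.
If one of the witnesses is nonperiodic,
then the four equations it satisfies contradict what we just proved.
If all are periodic, then the five conditions $|h(U)| = |h(V)|$
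are linearly independent conditions on a vector in $\Q^3$, which is impossible.
\end{proof}

We now turn to an arbitrary number of variables.
One new variable is enough to double the size of a balanced system.

\begin{lemma} \label{lem:double}
If there is an independent system of $m$ balanced equations on $n$ variables,
then there is an independent system of $2m$ balanced equations on $n+1$ variables.
If the former has nonerasing witnesses, then so has the latter.
\end{lemma}

\begin{proof}
Let the equations be $(U_i,V_i)$, with witnesses $h_i$, for $1 \leq i \leq m$. Let
\[
    W = V_1 \dotsm V_m, \qquad W_i = V_1 \dotsm V_{i-1} U_i V_{i+1} \dotsm V_m.
\]
The words $h_j(W_i)$ and $h_j(W)$ always have the same length,
and they are equal if and only if $i \ne j$.
With a new variable $X_0$, consider the balanced equations
\[
    E_{i,k}: \ (X_0 W_i W^k,\ W^k W_i X_0), \qquad 1 \leq i \leq m, \quad k \in \{1,2\}.
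\]
For $l \in \{1,2\}$, extend $h_j$ to $h_{j,l}$ by setting $h_{j,l}(X_0) = w^l$, where $w = h_j(W)$.
Under $h_{j,l}$, the equation $E_{i,k}$ becomes $w^l u w^k = w^k u w^l$, where $u = h_j(W_i)$.
This holds if $l = k$.
If $l \ne k$, it is equivalent to $uw = wu$, and thus to $u = w$, because $|u| = |w|$.
So $h_{j,l}$ fails $E_{i,k}$ exactly when $i = j$ and $k \ne l$,
and $h_{i,3-k}$ is a witness for $E_{i,k}$.
\end{proof}

\begin{theorem} \label{thm:exp}
For all $n \geq 3$, we have $\IS(n) \geq 2^{n-1}$ and $\IS'(n) \geq 2^{n-1} - 1$.
\end{theorem}

\begin{proof}
Any two equations of Theorem~\ref{thm:hamai} share a nonperiodic solution,
so all four are balanced by Lemma~\ref{lem:plane}(c).
Applying Lemma~\ref{lem:double} $n-3$ times gives $2^{n-1}$ independent balanced equations.
The witness of any one of them is a nonperiodic solution of the others.
\end{proof}

All the witnesses in these lower bounds are nonerasing,
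and a system that is independent over a free semigroup is independent over the free monoid.
Theorems~\ref{thm:main} and~\ref{thm:exp} therefore hold for free semigroups as well.

\section{Conclusion}

The maximal size of an independent system of three-variable equations is now known exactly,
with and without the requirement of a nonperiodic solution.
For $n$ variables, the maximal size grows at least exponentially.

We have not been able to decide whether $\IS(n)$ is finite for $n \geq 4$.
Two parts of our upper bound are tied to three variables:
the classification of the solutions,
and the existence of a sum function shared by all of them.

The inequality $\IS(n) \geq 2^{n-1}$ is an equality for $n = 3$,
and for elementary reasons also for $n = 1$ and $n = 2$.
A natural next question is whether there are nine independent equations on four variables.

\end{document}
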